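# Polynomial equidistribution for all unipotent flows on semisimple arithmetic quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a polynomial rate in Ratner's equidistribution theorem for arbitrary one-parameter unipotent subgroups, real or $p$-adic, on arithmetic quotients of semisimple groups. An orbit segment equidistributes with a polynomial error unless an integral vector in a fixed representation stays short along the whole segment. This condition is also necessary. There is no restriction on the rank, the centralizer or the intermediate subgroups.

## 1. Introduction

Ratner's theorem [Ra] describes the limiting distribution of every unipotent orbit, but gives no rate. Polynomial rates are known for horospherical subgroups, for nilmanifolds [GT], and for closed orbits of semisimple groups [EMV]. For non-horospherical unipotent orbits in semisimple groups, the best previous results are the following.

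- Lindenstrauss and Mohammadi [LM] proved polynomial density of orbits of the upper triangular group in quotients of $\mathrm{SL}_2(\mathbb C)$ and $\mathrm{SL}_2(\mathbb R)^2$. Lin [L1] did so for $\mathrm{SL}_2(\mathbb Q_p)^2$. That paper is our starting point.
- Lindenstrauss, Mohammadi, Wang and Yang [LMW, Y, LMWY] proved polynomial equidistribution for unipotent flows in quasi-split groups of absolute rank two.
- Lin [L2] treated certain horospherical subgroups of a semisimple subgroup $H$, when $\operatorname{Lie}G/\operatorname{Lie}H$ is irreducible.
- Lindenstrauss, Mohammadi and Yang [LMY] sketched a proof for $S$-arithmetic forms of $\mathrm{SL}_2^n$.

We treat all semisimple groups and all one-parameter unipotent subgroups.

### Setting

Let $\mathbf G$ be a connected, simply connected, semisimple matrix group over $\mathbb Q$. Let $S\ni\infty$ be a finite set of places, let $G=\prod_{\nu\in S}\mathbf G(\mathbb Q_\nu)$, and let $\Gamma$ have finite index in $\mathbf G(\mathbb Z_S)$. Assume either that $\Gamma$ is a congruence subgroup, or that $S=\{\infty\}$ and $G$ has no compact factor. This assumption is used only for mixing. Put $X=G/\Gamma$, with invariant probability measure $m_X$.

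Fix $k=\mathbb Q_\nu$ with $\nu\in S$, and a one-parameter unipotent subgroup $u_r=\exp(re)$, $r\in k$, of $\mathbf G(k)$. Assume that it lies in no proper normal $\mathbb Q$-subgroup.

Give $X$ the metric induced by a right-invariant metric on $G$ that is locally bi-Lipschitz to the matrix norm. Put $\|\varphi\|=\sup|\varphi|+\operatorname{Lip}\varphi$. For a ball $B\subset k$ (an interval if $k=\mathbb R$), define
$$\operatorname{disc}(x,B)=\sup_{\|\varphi\|\le1}\Big|\frac1{|B|}\int_B\varphi(u_\tau x)\,d\tau-\int\varphi\,dm_X\Big|.$$

Let $W$ be the invariant complement of the $\mathbf G$-fixed vectors in the exterior algebra $\bigwedge\operatorname{Lie}\mathbf G$. Let $V$ be the same complement in $\bigwedge W$. Fix $\Gamma$-invariant lattices $W(\mathbb Z_S)$ and $V(\mathbb Z_S)$. For an $S$-adic vector $w$, write $\|w\|=\max_\nu\|w_\nu\|$ and $\operatorname{ct}(w)=\prod_\nu\|w_\nu\|$, and let $\|w\|_k$ be the norm of its $k$-component. Define
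$$\mathfrak D(g\Gamma,B)=\inf_{0\ne v\in V(\mathbb Z_S)}\ \sup_{\tau\in B}\ \operatorname{ct}(u_\tau gv).$$

**Theorem 1.** There are $\kappa,A,C>0$, depending only on $X$ and $u$, such that for every $x\in X$ and every ball $B\subset k$,
$$C^{-1}\big(2+\mathfrak D(x,B)\big)^{-A}\le \operatorname{disc}(x,B)\le C\,\mathfrak D(x,B)^{-\kappa}.$$

The upper bound is the main assertion. After multiplying $v$ by an $S$-unit and changing $A$, it says that for every $Q\ge2$ one of the following holds:

1. $\operatorname{disc}(g\Gamma,B)\le Q^{-1}$;
2. some nonzero $v\in V(\mathbb Z_S)$ satisfies, for all $\tau\in B$,
$$\|u_\tau gv\|\le Q^A,\qquad \|e\,u_\tau gv\|_k\le Q^A/|B|.\tag{1.1}$$

The second inequality in (1.1) comes from differentiating a polynomial that is bounded on $B$. Condition (1.1) is the linearized way of saying that the segment stays near the Dani–Margulis singular set [DM] of the proper $\mathbb Q$-subgroup $\operatorname{Stab}(v)$.

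**Corollary 2.** Suppose $e$ and $g$ have algebraic entries and $\{u_\tau g\Gamma\}$ is dense. Then $\operatorname{disc}(g\Gamma,\{|\tau|\le T\})\ll_g T^{-\kappa'}$ for some $\kappa'=\kappa'(g)>0$.

By the Jacobson–Morozov theorem, $u_r$ is the image of $\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)$ under a homomorphism $\mathrm{SL}_2(k)\to \mathbf G(k)$. Let $H$ be its image, and let $a(\lambda)$ be the image of $\operatorname{diag}(\lambda,\lambda^{-1})$.

**Corollary 3.** There is $A$ such that for all $g\in G$, $|\lambda|\ge1$ and $Q\ge2$, one of the following holds.

1. For every $\varphi$, the average of $\varphi(a(\lambda)u_rg\Gamma)$ over $|r|\le1$ is within $\|\varphi\|/Q$ of $\int\varphi\,dm_X$.
2. For some nonzero $v\in V(\mathbb Z_S)$, the vector $gv$ has norm at most $Q^A$ and is within $Q^A/|\lambda|$ of an $H$-fixed vector.

The proof uses compactness and gives no numerical value for $\kappa$. When (1.1) holds, we do not describe the distribution inside a smaller homogeneous space, nor derive the approximation by periodic orbits obtained in the cases above.

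### Method

A counterexample gives a set of orbit points with deficient dimension. An entropy inequality lets us assume that this set is ergodic and full in the $H$-directions, up to subpolynomial factors (§4). Polynomial families that nearly preserve the set generate an algebraic group $L$ (§5). Polynomial drift enlarges $L$ unless the pullback of $\operatorname{Lie}L$ to a fundamental domain has bounded entropy (§6). Arithmeticity then forces $L$ to be normal, which contradicts the dimension deficit (§7). Neither projection theorems nor Ratner's theorems are used.

The drift is Ratner's, in the form with an invariant complement explained in [E]. Section 4 combines the idea behind the entropy argument of Margulis–Tomanov [MT] with the submodularity method of Bénard–He [BH]. The use of mixing is in the spirit of Venkatesh [Ve]. The group $L$ is inspired by Hrushovski's stabilizer theorem [Hr]. Lemma 4 is a linear variant of the avoidance principle of [LMMS], and §7 is modelled on the closing lemma of [LMMSW].

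## 2. Mixing and avoidance

Write $\mathbf G$ over $k$ as a product of almost simple factors, and let $\mathbf G_1$ be the product of those in which $e$ is nontrivial. Then $G=G_1\times G'$, where $G_1=\mathbf G_1(k)\supset H$. Put $\mathfrak g=\operatorname{Lie}G_1$, $d=\dim\mathfrak g$ and $\mathfrak h=\operatorname{Lie}H$. The ideal generated by $\mathfrak h$ is $\mathfrak g$. Let $e_+=e,e_0,e_-$ be the standard basis of $\mathfrak h$. The letter $\alpha$ denotes small positive constants.

The spectral gap ([Cl] and [EMMV, §4] for congruence subgroups, [KS] otherwise) gives, after the usual smoothing,
$$\Big|\int\varphi(u_ry)\varphi(y)\,dm_X(y)\Big|\ll(1+|r|)^{-\alpha}\|\varphi\|^2\quad\text{if }\textstyle\int\varphi\,dm_X=0.\tag{2.1}$$

A nonzero vector-valued polynomial $P$ of bounded degree satisfies the Remez inequality on every ball $J$:
$$|\{\tau\in J:\|P(\tau)\|\le\varepsilon\sup\nolimits_J\|P\|\}|\ll\varepsilon^\alpha|J|.\tag{2.2}$$

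A *block* is a dyadic interval if $k=\mathbb R$, and a ball otherwise. Two blocks are nested or disjoint. Removing the maximal blocks of small average proves the following.

**(Stopping)** If $f\le1$ has average at least $\theta>0$ on a block $B$, then for a proportion at least $\theta/2$ of $\tau\in B$, the average of $f$ is at least $\theta/2$ on every block $J$ with $\tau\in J\subset B$.

**Lemma 4.** Let $B$ be a block, $x=g\Gamma$ and $Q\ge2$.

(a) If $\mathfrak D(x,B)\ge1$, the proportion of $\tau\in B$ for which $u_\tau x$ has no representative of norm at most $Q$ is $O(Q^{-\alpha})$.

(b) For each $a>0$ there is $b>0$, independent of $x,B,Q$, with the following property. If $\mathfrak D(x,B)\ge Q^b$, then only a proportion $O_a(Q^{-1})$ of $\tau\in B$ admit a nonzero $w\in W(\mathbb Z_S)$ with
$$\operatorname{ct}(u_\tau gw)\le Q^a,\qquad\|e\,u_\tau gw\|_k\le Q^{-b}\|u_\tau gw\|_k.$$

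*Proof.* For a rational subspace $\Delta\subset W$ of dimension $j\ge1$, let $v_\Delta$ be its primitive Plücker vector. Put
$$p_\Delta(\tau)=\operatorname{ct}(u_\tau gv_\Delta),\qquad q_\Delta(\tau)=p_\Delta(\tau)\,\big\|e|_{u_\tau g\Delta_k}\big\|.$$
Both are comparable to norms of polynomials of bounded degree. For $q_\Delta$, apply $e\otimes1$ to the image of $u_\tau gv_\Delta$ in $W\otimes\bigwedge^{j-1}W$.

If $\Delta$ is not $\mathbf G$-invariant, projecting $v_\Delta$ to $V$ gives $\sup_Bp_\Delta\gg\mathfrak D(x,B)$. If $\Delta$ is invariant, then $p_\Delta\gg1$. In that case also $q_\Delta\gg1$, because $e$ acts nontrivially on $\Delta_k$, so $e_0=[e,e_-]$ has a nonzero integer eigenvalue there.

(a) We have $\sup_Bp_\Delta\gg1$ for every $\Delta$. Under this condition, quantitative nondivergence [KM, KT] says that $u_\tau gW(\mathbb Z_S)$ has a nonzero vector with $\operatorname{ct}<\varepsilon$ for only a proportion $O(\varepsilon^\alpha)$ of $\tau$. Since $\operatorname{Lie}\mathbf G\subset W$, the other points have representatives of norm $\ll\varepsilon^{-O(1)}$, by [LMMS, Lemma 2.8].

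(b) Let $\mathcal B_j(a,b)$ be the set of $\tau\in B$ at which some $j$-dimensional $\Delta$ has
$$f_\Delta:=\max(Q^{-a}p_\Delta,\,Q^bq_\Delta)\le1.$$
We prove by downward induction on $j$ that for all $a,c$ there is $b$ with $|\mathcal B_j(a,b)|\ll Q^{-c}|B|$ whenever $\mathfrak D(x,B)\ge Q^b$. The case $j=1$ gives (b). We may assume $Q$ is large. Then invariant subspaces do not occur, which settles $j=\dim W$.

Put $c'=c/\alpha$ and take $b>a+c'$. For each $\Delta$ that occurs, consider the maximal blocks $J\subset B$ with $\sup_Jf_\Delta\le Q^{c'}$. They are proper subblocks, so (2.2) applied to the parent gives $\sup_Jf_\Delta\gg Q^{c'}$. Hence $f_\Delta\le1$ on only a proportion $O(Q^{-c})$ of $J$.

Let $Z$ be the set of points covered by two different pairs $(\Delta,J)$ and $(\Delta',J')$. Necessarily $\Delta\ne\Delta'$. Discard the proportion $O(Q^{-c})$ of points where some nonzero lattice vector has $\operatorname{ct}<Q^{-c'}$. At a remaining point of $Z$, Minkowski's theorems give bases of the translates of $\Delta$ and $\Delta'$ consisting of lattice vectors of norm at most $Q^{O(1)}$. Their images under $e$ have norm at most $Q^{O(1)-b}$. Here $O(1)$ does not depend on $b$.

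Choose a basis of the sum among these vectors. Its wedge has $\operatorname{ct}\ge Q^{-O(1)}$, and hence $k$-norm at least $Q^{-O(1)}$. So the point lies in $\mathcal B_{j'}(O(1),b-O(1))$ for some $j'>j$. By induction, $|Z|\ll Q^{-c}|B|$ if $b$ is large.

The blocks $J$ with $|J\cap Z|\ge|J|/2$ have a union of measure at most $2|Z|$. For the other pairs the sets $J\setminus Z$ are disjoint, so $\sum|J|\le2|B|$. Together these bounds give $|\mathcal B_j(a,b)|\ll Q^{-c}|B|$. ∎

## 3. Entropy at polynomial scales

### 3.1. Sequences

In §§3–7 we fix a nonprincipal ultrafilter on $\mathbb N$ and a sequence $R=R_n\to\infty$. Points, sets and random variables are sequences indexed by $n$. All statements and limits are taken along the ultrafilter. Implied constants and exponents such as $m,N,T,C,\varepsilon$ are independent of $n$, unless they are called *infinite*, meaning that they tend to infinity. "W.h.p." means with probability $1-o(1)$.

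We use the *diagonal principle* (countable saturation): if every finite subfamily of a countable family of termwise conditions can be satisfied, then all can be satisfied at once. For example, a quantity that is $o(1)$ for every fixed $m$ is $o(1)$ for some infinite $m$.

A number is *moderate* if it is $O(R^C)$ for some $C$, and *negligible* if it is $O(R^{-C})$ for every $C$. We write $\approx$ for equality up to a negligible error. A ball is *huge* if its radius exceeds $R^C$ for every $C$.

The moderate sequences in $k$ modulo the negligible ones form Robinson's field $K\supset k$. With the absolute value $\lim|z|^{1/\log R}$, it is complete and non-archimedean, of residue characteristic zero. Moderate matrices and polynomials *reduce* to matrices and polynomials over $K$.

### 3.2. Generic variables

If $\xi$ takes at most $R^{O(1)}$ values, let $h(\xi\mid\zeta)$ be the limit of its conditional Shannon entropy divided by $\log R$. Normalize mutual information $I$ in the same way. We say that $\zeta$ *determines* $\xi$ if, outside an event of probability $o(1)$, each value of $\zeta$ allows only $R^{o(1)}$ values of $\xi$. Then $h(\xi\mid\zeta)=0$.

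Let $s$ be a random point of a specified ball in $k^j$. Let $D(s\mid\zeta)$ be the expected relative entropy of its conditional law with respect to the uniform law, normalized in the same way. Call $s$ *generic over $\zeta$* if $D(s\mid\zeta)=0$. The chain rules read
$$D(s,s'\mid\zeta)=D(s\mid\zeta)+D(s'\mid s,\zeta),\qquad D(s\mid\zeta,\zeta')=D(s\mid\zeta)+I(s;\zeta'\mid\zeta).$$
A uniform point of a subset of relative measure $R^{-o(1)}$ is generic. If $s$ is generic over $\zeta$, the following hold.

**(G1)** W.h.p. $s$ avoids any set, depending on $\zeta$, of relative measure at most $R^{-\varepsilon}$.

**(G2)** Suppose that, outside an event of probability $o(1)$, each value of $(\xi,\zeta)$ confines $s$ to a set of relative measure at most $R^{-a+o(1)}$. Then $h(\xi\mid\zeta)\ge a$.

(G1) is the data processing inequality. For (G2), apply (G1) to the union of the sets belonging to values of $\xi$ with conditional probability at least $R^{-a+2\varepsilon}$.

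An *$N$-block* is a block of the largest available measure not exceeding $R^N$. Write $\tau_N$ for the $N$-block containing $\tau$. If $\tau$ is generic in a huge ball, it is generic in $\tau_N$ over $\tau_N$. Consequently:

**(G3)** If $\tau^*$ is a conditionally independent copy of such a $\tau$ given $\tau_N$, then $\tau^*-\tau$ is generic over $\tau$, in a ball about $0$ of radius $\asymp R^N$.

### 3.3. Cells

A *box* $\Lambda\subset\mathfrak g$ is a symmetric convex body, or a $\mathbb Z_p$-lattice if $k=\mathbb Q_p$, such that for some $C,c>0$,
$$\{\|v\|\le R^{-C}\}\subset\Lambda\subset\{\|v\|\le R^{-c}\},\qquad[\Lambda,\Lambda]\subset R^{-c}\Lambda.$$
Dilation by a positive real means dilation by a scalar of comparable absolute value.

By the Baker–Campbell–Hausdorff formula, a bounded product of copies of $\exp\Lambda$ lies in $\exp(O(1)\Lambda)$. A maximal disjoint family of sets $\exp(\Lambda)g_i$ therefore gives a Borel partition of $G_1$ into *$\Lambda$-cells*, lying between $\exp(\Lambda)g_i$ and $\exp(O(1)\Lambda)g_i$. A right translate of a cell meets $O(1)$ cells. Let $[y]_\Lambda$ be the cell of $y\in G_1$, replaced by a dummy symbol if $\|y\|>R$.

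When $\Lambda$ is the ball of radius $R^{-m}$, we speak of $m$-cells and write $[y]_m$. We also use $[\cdot]_m$ for discretization at scale $R^{-m}$ in $k^j$ and in Grassmannians.

For $x\in X$, choose measurably a representative $g(x)$ of least norm. Let $\hat x$ be its $G_1$-component and put $[x]_\Lambda=[\hat x]_\Lambda$. A random $x$ is *tight* if $\|g(x)\|\le R^{o(1)}$ w.h.p. For tight points:

**(C1)** If $\Lambda'\subset R^{o(1)}\Lambda$, then $[x]_{\Lambda'}$ determines $[x]_\Lambda$, and $h([x]_{\Lambda'}\mid[x]_\Lambda)\le\lim\log_R(\operatorname{vol}\Lambda/\operatorname{vol}\Lambda')$.

**(C2)** The pair $([x]_\Lambda,[x]_{\Lambda'})$ and $[x]_{\Lambda\cap\Lambda'}$ determine each other.

**(C3)** Let $b\in G_1$, and suppose $bx$ is tight. If $\operatorname{Ad}(b)\Lambda$ and $\Lambda'$ agree up to dilation by $R^{o(1)}$, then, given $b$, the variables $[x]_\Lambda$ and $[bx]_{\Lambda'}$ determine each other.

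The first two follow by comparing volumes. For (C3), if $x_1,x_2$ have the same cell, then $g(x_2)=\exp(v)g'g(x_1)$ with $v\in O(1)\Lambda$ and $g'\in G'$ of norm $R^{o(1)}$. Thus
$$g(bx_2)=\exp(\operatorname{Ad}(b)v)\,g'\,g(bx_1)\,\gamma,\qquad\gamma\in\Gamma,\quad\|\gamma\|\le R^{o(1)}.\tag{3.1}$$
There are only $R^{o(1)}$ such $\gamma$.

## 4. From a counterexample to a regular set

### 4.1. A dimension deficit

Suppose the upper bound in Theorem 1 fails. Choose $x_n,B_n$ with $\operatorname{disc}>n\,\mathfrak D^{-1/n}$, and put $R=\mathfrak D^{1/\sqrt n}$. Then $R\to\infty$.

If $k=\mathbb R$, pass to a dyadic subinterval of relative length comparable to the discrepancy, on which the discrepancy remains comparable. By (2.2) this costs a factor $R^{o(1)}$ in $\mathfrak D$. We obtain $x$, a block $B$, and a real $\varphi$ with $\|\varphi\|\le1$ and $\int\varphi\,dm_X=0$, such that
$$\frac1{|B|}\int_B\varphi(u_\tau x)\,d\tau\ge\theta=R^{-o(1)},\qquad\mathfrak D(x,B)\ge R^C\ \text{ for every }C.$$
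Minkowski's theorem gives $\mathfrak D(x,B)\ll(1+|B|)^{O(1)}$, so $B$ is huge.

By (Stopping) and Lemma 4(a), there is $\mathcal T_0\subset B$ of relative measure $R^{-o(1)}$ with two properties. For $\tau\in\mathcal T_0$ we have $\|g(u_\tau x)\|\le R^{o(1)}$. Moreover, the orbit average of $\varphi$ on every subblock containing $\tau$ is at least $\theta/2$.

**Lemma 5.** There is $c_0>0$ such that, for each $m\ge1$, the points $\widehat{u_\tau x}$ with $\tau\in\mathcal T_0$ meet at most $R^{(d-c_0)m+o(1)}$ $m$-cells.

*Proof.* Let $\rho\asymp R^{m/(2d)}$ be a block size. Let $Y$ be the set of $y\in X$ such that $r\mapsto\varphi(u_ry)$ has average at least $\theta/4$ on some ball of measure $\rho$ containing $0$. After lowering the threshold to $\theta/8$, it suffices to test $O(1/\theta)$ balls. So (2.1) and Chebyshev's inequality give $m_X(Y)\ll\theta^{-3}\rho^{-\alpha}$.

Let $\Omega$ be the product of the $R^{-m}$-ball in $G_1$ and the $c\theta$-ball in $G'$, with $c$ small. Conjugation by $u_r$ with $|r|\le\rho$ expands the first ball by $O(\rho^d)$ and fixes the second. Hence $\Omega u_\tau x\subset Y$ for $\tau\in\mathcal T_0$.

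Choose one $\tau$ for each cell that is met. The sets $\Omega g(u_\tau x)$ have bounded overlap and measure $R^{-dm-o(1)}$. They lie in a norm ball of radius $R^{o(1)}$, which maps to $X$ with multiplicity $R^{o(1)}$. The lemma follows with $c_0=\alpha/(2d)$. ∎

### 4.2. An entropy inequality

Write $\mathfrak g=\mathfrak h\oplus\mathfrak r$ with $\mathfrak r$ invariant under $H$. For exponents $0<p<2q$, the set
$$\Lambda(p,q)=\{v\in\mathfrak h:\|v\|\le R^{-p}\}+\{v\in\mathfrak r:\|v\|\le R^{-q}\}$$
is a box. We take $\Lambda(m,m)$ as the ball defining $m$-cells.

For real $t$, choose $\lambda_t$ with $|\lambda_t|\asymp R^t$, a power of $2$ if $k=\mathbb R$. Put $a_t=a(\lambda_t)$ and
$$\sigma=\lambda_t^{-2}\tau,\qquad x_t=a_t^{-1}u_\tau x=u_\sigma a_t^{-1}x.$$
The quantity $\mathfrak D(a_t^{-1}x,\lambda_t^{-2}B)$ still exceeds every power of $R$. So Lemma 4 applies to this orbit, with exponents independent of $t$. In particular, $x_t$ is tight whenever $\tau$ is generic in $B$.

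Consider the countably many tuples $i=(t,p,q,N)$ with $t$ rational and $p\le q$, $N$ positive integers. Let $\pi_i(\tau)$ be the proportion of $\sigma'\in\sigma_N$ for which $[u_{\sigma'}a_t^{-1}x]_{\Lambda(p,q)}=[x_t]_{\Lambda(p,q)}$. Each $-\log_R\pi_i$ is bounded outside a proportion $R^{-1}$ of $B$.

Choose $(F_i)$ in the support of the limiting joint law of these functions on $\mathcal T_0$. The diagonal principle gives $\mathcal T_1\subset\mathcal T_0$, of relative measure $R^{-o(1)}$, on which
$$\pi_i=R^{-F_i+o(1)}\quad\text{for every }i.\tag{4.1}$$

Let $\tau$ be uniform on $\mathcal T_1$. For real $t$, $0<p<2q$ and $N>0$, define
$$F(t,p,q,N)=h\big([x_t]_{\Lambda(p,q)}\mid\sigma_N\big).$$
By (4.1), at most $R^{F_i+o(1)}$ cells occur in each $N$-block. Together with (G2), this gives $F(i)=F_i$. The function $F$ is nondecreasing in $N$. By (C1) and (C3) it is locally Lipschitz, and $\partial_pF\le3$.

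**Lemma 6.** Almost everywhere,
$$(2\partial_N-\partial_t)F\ \ge\ \tfrac12(3-\partial_pF)\ \ge\ 0.$$

*Proof.* Fix $t$ and $N$. Let $\sigma+r$ and $\sigma+r'$ be two further conditionally independent copies of $\sigma$ given $\sigma_0$. By (G3), $(r,r')$ is generic over $\sigma$. In particular $|r-r'|\ge R^{-o(1)}$ w.h.p.

Let $b\in H$ be the image of
$$\begin{pmatrix}1&-r\\0&1\end{pmatrix}\begin{pmatrix}1&0\\(r-r')^{-1}&1\end{pmatrix}.$$
W.h.p. it has norm at most $R^{o(1)}$. Direct calculation shows the following.

- $u_rb$ is lower triangular.
- $u_{r'}b$ is a lower triangular element times the Weyl element.
- W.h.p. all three coordinates of $\operatorname{Ad}(b^{-1})e$ in the basis $e_+,e_0,e_-$ have size $R^{o(1)}$.

Extend $e_+,e_0,e_-$ by a weight basis of $\mathfrak r$, and let $\omega\in\mathbb Z^d$ be the vector of weights. For $\beta\in\mathbb R^d$, let $\Lambda(\beta)$ be the coordinate box with sides $R^{-\beta_i}$. Let $\beta_{p,q}$ equal $p$ on the $\mathfrak h$-coordinates and $q$ on the others. For $\beta$ near $\beta_{p,q}$, put
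$$f(\beta)=h\big([b^{-1}x_t]_{\Lambda(\beta)}\mid r,r',\sigma_N\big).$$
By (C1) and (C2), $f$ is Lipschitz and submodular:
$$f(\max(\beta,\beta'))+f(\min(\beta,\beta'))\le f(\beta)+f(\beta').$$
Write $\mathbf 1_A$ for the indicator vector of a set of coordinates. We claim that for small $\varepsilon>0$,
$$f(\beta_{p,q})=F(t,p,q,N),\tag{4.2}$$
$$f(\beta_{p,q}\pm\varepsilon\omega)\le F(t-\varepsilon,p,q,N+2\varepsilon),\tag{4.3}$$
$$f(\beta_{p,q}+\varepsilon\mathbf 1_{\{i\}})=f(\beta_{p,q})+\varepsilon\qquad(i=e_+,e_0,e_-).\tag{4.4}$$

For (4.2), use (C3) and $I(\sigma;r,r')=0$.

For (4.3), lower triangular elements of norm $R^{o(1)}$ preserve $\Lambda^+=\Lambda(\beta_{p,q}+\varepsilon\omega)$ up to $R^{o(1)}$, and the Weyl element reverses weights. So the two left sides are the conditional entropies of $[u_rx_t]_{\Lambda^+}$ and $[u_{r'}x_t]_{\Lambda^+}$. Drop $r,r'$ from the conditioning. Given $\sigma_N$, both points have the law of $x_t$. Now apply (C3) with $a_{t-\varepsilon}^{-1}a_t$, which carries $\Lambda^+$ to $\Lambda(p,q)$ up to bounded dilation.

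For (4.4), the upper bound is (C1). For the lower bound, condition further on $\sigma_{-p}$, which determines the $\Lambda(\beta_{p,q})$-cell. As $\sigma$ varies in this block, $b^{-1}x_t$ moves along the one-parameter group of $\operatorname{Ad}(b^{-1})e$. Its representative does the same, up to $R^{o(1)}$ possible right factors from $\Gamma$. The finer cell therefore confines $\sigma$ to relative measure $R^{-\varepsilon+o(1)}$. Since $\sigma$ is generic over $(r,r')$, (G2) applies.

Let $\psi$ be a smooth compactly supported probability density on $\{0<p<2q\}$. For small $\beta$, put
$$\Phi(\beta)=\iint\big(f(\beta_{p,q}+\beta)-f(\beta_{p,q})\big)\psi(p,q)\,dp\,dq.$$
This function is submodular and $\Phi(0)=0$. Moving a diagonal translation onto $\psi$, and using that $f$ is Lipschitz, gives a constant $\mu$ with
$$\Phi(\beta+\eta\mathbf 1)=\Phi(\beta)+\mu\eta+O_\psi(\varepsilon^2)\qquad\text{for }\beta,\eta=O(\varepsilon).\tag{4.5}$$

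For $-d\le j<d$, submodularity and (4.5) give
$$\begin{aligned}\Phi(\varepsilon\min(\omega,j+1))-\Phi(\varepsilon\min(\omega,j))&\ge\Phi(\varepsilon j\mathbf 1+\varepsilon\mathbf 1_{\omega>j})-\Phi(\varepsilon j\mathbf 1)\\&=\Phi(\varepsilon\mathbf 1_{\omega>j})+O(\varepsilon^2).\end{aligned}$$
For disjoint sets of coordinates, put
$$\mathcal I(A,A')=\Phi(\varepsilon\mathbf 1_A)+\Phi(\varepsilon\mathbf 1_{A'})-\Phi(\varepsilon\mathbf 1_{A\cup A'}).$$
Sum the preceding inequality over $j$, do the same for $-\omega$, and add. Using (4.5) again, we get
$$\Phi(\varepsilon\omega)+\Phi(-\varepsilon\omega)\ge\sum_{j=-d}^{d-1}\mathcal I(\{\omega>j\},\{\omega\le j\})-O(\varepsilon^2).$$

By submodularity, $\mathcal I$ is nonnegative and nondecreasing in both sets. Keep only $j=0$ and $j=-1$. By (4.4), the sum is at least
$$\mathcal I(\{e_+\},\{e_0,e_-\})+\mathcal I(\{e_0\},\{e_-\})=3\varepsilon-\Phi(\varepsilon\mathbf 1_{\{e_+,e_0,e_-\}}).$$
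Writing $F$ for $F(t,p,q,N)$, we conclude from (4.2) and (4.3) that
$$2\iint\big(F(t-\varepsilon,p,q,N+2\varepsilon)-F\big)\psi\ \ge\ 3\varepsilon-\iint\big(F(t,p+\varepsilon,q,N)-F\big)\psi-O(\varepsilon^2).$$
Divide by $\varepsilon$ and let $\varepsilon\to0$. ∎

### 4.3. The regular set

**Proposition 7.** There are a point $x_*\in X$, a subset $\mathcal T$ of relative measure $R^{-o(1)}$ in a huge block, and numbers $F(m)\le(d-c_0)m$ for integers $m\ge1$, with the following properties. Write $g_\tau=g(u_\tau x_*)$, and let $y_\tau$ be its $G_1$-component.

- **(R1)** $\|g_\tau\|\le R^{o(1)}$ for all $\tau\in\mathcal T$.
- **(R2)** If $\tau\in\mathcal T$ and $0\ne w\in W(\mathbb Z_S)$ is moderate, then $\|eg_\tau w\|_k$ is not negligible.
- **(R3)** The set $\{y_\tau:\tau\in\mathcal T\}$ meets at most $R^{F(m)+o(1)}$ $m$-cells.
- **(R4)** It meets at most $R^{F(m)-3(m-1)+o(1)}$ cells of $\Lambda(1,m)$.
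- **(R5)** For all $m$ and $\varepsilon>0$ there is $N$ such that, in every $N$-block, the $\tau\in\mathcal T$ with $y_\tau$ in any given $m$-cell have relative measure at most $R^{-F(m)+\varepsilon}$.

*Proof.* Lemmas 5 and 6 give, for $t\ge0$,
$$F(t,m,m,N)\le F(0,m,m,N+2t)\le(d-c_0)m.\tag{4.6}$$
Put
$$\delta_m(t,N)=3(m-1)-F(t,m,m,N)+F(t,1,m,N)\ge0.$$
Integrate Lemma 6 over $p\in[1,m]$, $t\in[0,j]$ and $N\in[1,j]$. By continuity we may take $q=m$. Since $0\le F\le dm$ there,
$$\int_0^j\!\int_1^j\delta_m(t,N)\,dN\,dt\le6dm^2j.$$
So there are rational $t_j\ge0$ for which $\sum_m2^{-m}\int_1^j\delta_m(t_j,N)\,dN$ is bounded independently of $j$.

Pass to a subsequence such that $F(t_j,p,q,N)\to F^*(p,q,N)$ for all positive integers $p\le q$, locally uniformly in $N\ge1$. Let $F^*(p,q)$ be the increasing limit as $N\to\infty$, and put $F(m)=F^*(m,m)$. By (4.6), $F(m)\le(d-c_0)m$. The limit of $\delta_m(t_j,\cdot)$ is integrable on $[1,\infty)$, so
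$$F^*(1,m)=F(m)-3(m-1).$$

Given an integer $i$, choose $j$ such that $|F(t_j,p,q,N)-F^*(p,q,N)|<1/i$ for all positive integers $p\le q\le i$ and $N\le i$. Take the point $a_{t_j}^{-1}x$ and the set $\lambda_{t_j}^{-2}\mathcal T_1$. Remove the times whose representative has norm greater than $R^{1/i}$. Also remove the exceptional times of Lemma 4(b), for $Q=R$ and integers $a\le i$. What remains has relative measure at least $R^{-1/i}$ in some $i$-block. Restrict to that block.

By (4.1), for $p\le q\le i$ the resulting set meets at most $R^{F^*(p,q)+2/i}$ cells of $\Lambda(p,q)$. For $m,N\le i$, each $m$-cell accounts for relative measure at most $R^{-F^*(m,m,N)+2/i}$ in any $N$-block.

Now apply the diagonal principle. Property (R2) survives because the exponent $b$ in Lemma 4(b) does not depend on $j$. ∎

The next three sections show that such a set cannot exist.

## 5. Symmetries

A *sample* is a random time $\tau\in\mathcal T$ that is generic in some huge ball, together with the point $y=y_\tau$. By (R3), (R5) and (G2), every sample satisfies
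$$h([y]_m)=F(m)=\lim_{N\to\infty}h([y]_m\mid\tau_N).\tag{5.1}$$
This is our substitute for ergodicity.

Call $E\subset G_1$ *thin* if it meets at most $R^{F(m)+o(1)}$ $m$-cells for each $m$. A negligible neighbourhood of a thin set is thin. So is a union of $R^{o(1)}$ right translates of a thin set.

Let $P:k^j\to G_1$ be a polynomial map with bounded $j$, degree and coefficients. Call $P$ a *symmetry* of the sample $y$ if there are a thin set $E$ and a random $s$ in the unit ball, generic over $\tau$, such that
$$P(s)y\in E\quad\text{w.h.p.}$$
We allow extensions of the probability space. The symmetry is *returning* if we can arrange $P(s)y\approx y_{\tau'}$, where $\tau'$ has the law of $\tau$.

To show that $P$ is a symmetry, it is enough to replace genericity by
$$h([s]_m\mid[y]_m)=jm\quad\text{for every }m.\tag{5.2}$$
Indeed, (5.2) then holds for some infinite $M$, with an error $o(\log R)$ in the unnormalized entropy. Given $\tau$, draw $[\tilde s]_M$ from the conditional law of $[s]_M$ given $[y]_M$, and draw $\tilde s$ uniformly in that small cube. Then $\tilde s$ is generic over $\tau$, and $(\tilde s,y)$ is negligibly close to a pair with the law of $(s,y)$.

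**Lemma 8.** If $P$ is a symmetry, then $(s,s')\mapsto P(s')^{-1}P(s)$ is a returning symmetry. A product of returning symmetries, in separate variables, is returning.

*Proof.* Given $s$, the variables $[P(s)y]_m$ and $[y]_m$ determine each other. Thinness and (5.1) give
$$I(s;[P(s)y]_m)\le F(m)-h([y]_m\mid s)=0.$$
So $s$ is generic over $[P(s)y]_M$ for some infinite $M$. Let $(\tau',s')$ be a conditionally independent copy of $(\tau,s)$ given this cell. Then $s'$ is generic over $(\tau,s)$, and $P(s')^{-1}P(s)y\approx y_{\tau'}$.

For a product, attach the second coupling to $\tau'$, conditionally independently of the first, and use the chain rule. ∎

Let $L(y)$ be the algebraic subgroup of $\mathbf G_1$ over $K$ generated by the reductions of all the maps $P(s')^{-1}P(s)$, where $P$ is a symmetry of $y$. These maps have irreducible images containing the identity, and these images are closed under inversion. By [Bo, Proposition 2.2], $L(y)$ is connected and defined over $K$, and a finite product of the maps is onto $L(y)$ over $\bar K$. By Lemma 8, there is therefore a **returning symmetry $P_0$ whose reduction is dominant onto $L(y)$**.

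**Lemma 9.** $L(y)$ contains $H$.

*Proof.* By (R4) and (5.1), $h([y]_m\mid[y]_{\Lambda(1,m)})\ge3(m-1)$. This persists, with unnormalized error $o(\log R)$, for some infinite $M$. Let $y'$ be a conditionally independent copy of the sample given $[y]_{\Lambda(1,M)}$.

Choose a basis $n_1,n_2,n_3$ of $\mathfrak h$ consisting of nilpotent elements. Put $P(s)=\prod_{i=1}^3\exp(\lambda s_in_i)$, where $|\lambda|$ is a sufficiently large bounded multiple of $R^{-1}$. Then $y'y^{-1}$ is within $O(R^{-M})$ of $P(s)$ for some $s$ in the unit ball.

Given $\tau$, the cell $[s]_{M-1}$ leaves $O(1)$ choices for $[y']_M$. So $[s]_{M-1}$ has full entropy given $\tau$, up to $o(\log R)$, and (5.2) holds. Thus $P$ is a symmetry. We have $P(0)=1$, and the reduction of $P$ is dominant onto the Zariski closure of $H$. ∎

**Fix from now on a sample $y$ for which $L=L(y)$ has maximal dimension**, together with its map $P_0$.

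By Lemma 9, $\operatorname{Lie}L$ is an $\mathfrak h$-submodule of $\mathfrak g\otimes K$. It is therefore given by subspaces of the multiplicity spaces of $\mathfrak g$. Lift these subspaces to $k$, and choose complements with bounded projections. This gives an $H$-invariant decomposition
$$\mathfrak g=\mathfrak l\oplus\mathfrak s$$
with bounded projections, where $\mathfrak l$ reduces to $\operatorname{Lie}L$. We use the following fact:
$$\text{if }\|v\|\le R^{-c}\text{ and }\exp v\text{ reduces into }L,\text{ then }\operatorname{dist}(v,\mathfrak l)\approx0.\tag{5.3}$$
Indeed, if a polynomial $f$ vanishes on $L$, then the convergent series $f(\exp tv)$ over $K$ vanishes at all integers $t$. By Strassmann's theorem it vanishes identically.

Define
$$\xi=\operatorname{Ad}(y^{-1})\mathfrak l\in\operatorname{Gr}(\mathfrak g),\qquad\ell(\Lambda)=-\lim\log_R\operatorname{vol}_{\mathfrak l}(\Lambda\cap\mathfrak l).$$

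**Lemma 10.** There is $C$ such that, for every box $\Lambda$ and every $m$,
$$h([y]_\Lambda\mid[\xi]_m)\ge\ell(\Lambda)-C.$$

*Proof.* Let $y'\approx P_0(s)y$ be the returning coupling. Then $\xi'=\operatorname{Ad}(y'^{-1})\mathfrak l\approx\xi$, so $\tau$ determines $[\xi']_m$. Hence
$$h([y]_\Lambda\mid[\xi]_m)=h([y']_\Lambda\mid[\xi']_m)\ge h([P_0(s)y]_\Lambda\mid\tau).$$

Let $l=\dim L$. Since $P_0$ is dominant and the characteristic is zero, there are $l$ matrix coordinates $\pi$ and $l$ variables for which the Jacobian $J(s)$ of $\pi\circ P_0$ has nonzero reduction. By (2.2) in several variables and (G1), w.h.p. $|J(s)|\ge R^{-C}$. Here $C$ depends only on $P_0$.

Fix $\tau$ and a $\Lambda$-cell. If $P_0(s)y$ and $P_0(s_1)y$ both lie in it, then (5.3) shows that $\log(P_0(s)P_0(s_1)^{-1})$ lies in a negligible neighbourhood of $O(1)(\Lambda\cap\mathfrak l)$. Thus $\pi(P_0(s))$ lies in a subset of $k^l$ of measure $O(\operatorname{vol}_{\mathfrak l}(\Lambda\cap\mathfrak l))$.

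Fix the other variables and change variables in the chosen $l$. Bézout's theorem bounds the number of nondegenerate preimages of a point. So the set of such $s$ with $|J(s)|\ge R^{-C}$ has measure at most $R^{C-\ell(\Lambda)+o(1)}$. Apply (G2). ∎

## 6. Polynomial drift

For $T\ge0$, consider the box
$$\Lambda_T=\{v:\|\operatorname{Ad}(u_r)v\|\le R^{-1}\text{ for all }|r|\le R^T\}.$$
Put $\zeta=[y]_{\Lambda_T}$. Let $\tau+r$ be a conditionally independent copy of $\tau$ given $\tau_T$. By (G3), $r$ is generic over $\tau$ in a ball $\{|r|\le|\rho|\}$, where $\rho\in k$ and $|\rho|\asymp R^T$.

Next let $\tau'$ be a conditionally independent copy of $\tau$ given $(r,\zeta)$. All four times $\tau,\tau',\tau+r,\tau'+r$ have the same law, so all lie in $\mathcal T$. Conditional independence gives
$$I(r;\tau,\tau'\mid\zeta)\le I(r;\tau\mid\zeta)+I(r;\tau'\mid\zeta)=0.$$
Therefore **$r$ is generic over the pair $(\tau,\tau')$**. Write
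$$y_{\tau'}y_\tau^{-1}=\exp v,\quad v\in O(1)\Lambda_T,\qquad P(s)=u_{\rho s}\exp(v)\,u_{-\rho s}.$$
The polynomial $P$ depends only on $(\tau,\tau')$, and equals $1+O(R^{-1})$ on the unit ball.

**Proposition 11.** For each $m$ there is $T_m$ such that, for every fixed $T\ge T_m$, w.h.p.
$$\operatorname{dist}(\operatorname{Ad}(P(0))\mathfrak l,\mathfrak l)\le R^{-m},\qquad\sup_{|s|\le1}\operatorname{dist}\big(\log(P(0)^{-1}P(s)),\mathfrak l\big)\le R^{-m}.\tag{6.1}$$

*Proof.* Put $z=y_{\tau+r}$ and $z'=y_{\tau'+r}$. Use the coupling for $P_0$ to attach variables $s_0$ to $\tau+r$ and $s_0'$ to $\tau'+r$, conditionally independently of everything else. Each is generic over $(\tau,\tau',r)$. For a thin set $E$ independent of $T$, w.h.p.
$$P_0(s_0)z\in E,\qquad P_0(s_0')z'\in E.\tag{6.2}$$

Suppose that, for arbitrarily large $T$, (6.1) fails with positive limiting probability. For each such $T$, Markov's inequality gives a value of $(\tau,\tau')$ that violates (6.1) and such that, conditionally on this value,

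- $r$ is generic;
- $s_0$ and $s_0'$ are generic over $r$;
- (6.2) holds w.h.p.

By the diagonal principle, such data also exist with $T$ infinite. Work with these data. The pair $(\tau,\tau')$ and the polynomial $P$ are now deterministic.

The time $\tau+r$ is generic in a huge ball, so $z$ is a sample. By (6.2), $P_0$ is a symmetry of $z$. Thus $L(z)\supset L$, and maximality gives $L(z)=L$.

Put $s=r/\rho$. For fixed $m'$ and $N$, the block $(\tau+r)_N$ determines $[s]_{m'}$, because $T$ is infinite. Hence
$$I([s]_{m'};[z]_{m'})\le F(m')-h([z]_{m'}\mid(\tau+r)_N).$$
By (5.1), applied to the sample $z$, the right side tends to $0$ as $N\to\infty$. So $h([s]_{m'}\mid[z]_{m'})=m'$. Since $s_0'$ is generic over $r$, the pair $(s,s_0')$ satisfies (5.2) for $z$.

By (R1) and (3.1), $P(s)z=z'\gamma$, where $\gamma$ is the $G_1$-component of one of $R^{o(1)}$ lattice elements. So (6.2) places $P_0(s_0')P(s)z$ in a thin set w.h.p. Thus $P_0(s_0')P(s)$ is a symmetry of $z$.

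By the definition of $L(z)$ and the dominance of $P_0$, we obtain over $K$
$$P(s_1)^{-1}L\,P(s_2)\subset L\qquad\text{for all }s_1,s_2.$$
So $P(0)$ normalizes $L$, and $P(0)^{-1}P(s_2)\in L$. By (5.3), both quantities in (6.1) are negligible. This contradicts the choice of the pair. ∎

**Proposition 12.** $\sup_m h([\xi]_m)<\infty$.

*Proof.* The times $\tau,\tau'$ are independent given $(r,\zeta)$, and $I(r;\tau)=0$. So every function $\chi$ of $\tau$ with at most $R^{O(1)}$ values satisfies
$$h(\chi\mid\zeta)=h(\chi\mid\zeta,r,\tau')\le h(\chi\mid\tau').\tag{6.3}$$

If $T\ge T_{m+1}$, the first inequality in (6.1) and (R1) show that $\tau'$ determines $[\xi]_m$. Hence
$$h([\xi]_m\mid[y]_{\Lambda_T})=0.\tag{6.4}$$

Now let $T\ge T_2$, and write $v=v_{\mathfrak l}+v_{\mathfrak s}$. We have
$$\log(P(0)^{-1}P(s))=\operatorname{Ad}(u_{\rho s})v-v+O(R^{-2}).$$
Both summands of $\mathfrak g$ are $H$-invariant. So the second inequality in (6.1) gives, w.h.p.,
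$$\|\operatorname{Ad}(u_{r_1})v_{\mathfrak s}-v_{\mathfrak s}\|\ll R^{-2}\qquad\text{for all }|r_1|\le R^T.$$
This polynomial has degree less than $d$. It is therefore $O(R^{-1})$ for $|r_1|\le R^{T+1/d}$. Consequently
$$v\in O(1)\Lambda',\qquad\Lambda'=\Lambda_{T+1/d}+(\Lambda_T\cap\mathfrak l).$$
The set $\Lambda'$ is a box, because $[\Lambda_T,\Lambda_T]\subset O(R^{-1})\Lambda_T\subset O(R^{-1/d})\Lambda_{T+1/d}$. Thus $\tau'$ determines $[y]_{\Lambda'}$. By (6.3) and (C1),
$$h([y]_{\Lambda_{T+1/d}})-h([y]_{\Lambda_T})\le\ell(\Lambda_{T+1/d})-\ell(\Lambda_T).$$
Summing gives a constant $C'$ such that
$$h([y]_{\Lambda_T})\le\ell(\Lambda_T)+C'\qquad\text{for all }T\in T_2+\tfrac1d\mathbb N.$$

Given $m$, take such a $T\ge T_{m+1}$. By (6.4) and Lemma 10,
$$h([\xi]_m)=h([y]_{\Lambda_T})-h([y]_{\Lambda_T}\mid[\xi]_m)\le C'+C.$$
Neither constant depends on $m$. ∎

## 7. Closing the orbit

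**Proposition 13.** $\mathfrak l=\mathfrak g$.

*Proof.* **Many lattice elements fix one subspace.** By Proposition 12, for some infinite $M$ the Shannon entropy of $[\xi]_M$ is $O(\log R)$. With probability at least $1/2$, it therefore takes one of $R^{O(1)}$ values. By (G1) and pigeonholing, $[\xi]_M$ is constant on a set $\mathcal T'\subset\mathcal T$ of relative measure at least $R^{-O(1)}$ in a huge block.

By (Stopping), there are $\tau^\circ\in\mathcal T'$ and $C_1$ such that, for every fixed $N\ge1$, the set
$$A_N=\{r:|r|\le R^N,\ \tau^\circ+r\in\mathcal T'\}$$
has measure at least $R^{N-C_1}$. Put $g=g_{\tau^\circ}$, and let $\xi^\circ\subset\mathfrak g\otimes K$ be the reduction of $\operatorname{Ad}(g^{-1})\mathfrak l$. For $r\in A_N$, write
$$u_rg=g_{\tau^\circ+r}\,\gamma_r,\qquad\gamma_r\in\Gamma.\tag{7.1}$$
The element $\gamma_r$ is moderate. It fixes $\xi^\circ$, since $u_r$ preserves $\mathfrak l$ and $[\xi]_M$ is constant on $\mathcal T'$.

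Let $\mathcal Q$ be the field of sequences of rationals of moderate height, modulo the ultrafilter. Its nonzero elements are moderate and not negligible in $k$, so $\mathcal Q$ embeds in $K$. All the $\gamma_r$, for all fixed $N$, lie in $\mathbf G(\mathcal Q)$. Let $\mathbf M$ be the Zariski closure over $\mathcal Q$ of the group they generate. Then $\mathbf M$ fixes $\xi^\circ$.

**The Lie algebra of $\mathbf M$ is an ideal.** We may assume it is nonzero. It is defined over $\mathcal Q$, so it has a moderate primitive $S$-integral Plücker vector $w$. Each $\gamma_r$ normalizes it, and hence multiplies $w$ by an $S$-unit. By (7.1) and (R1),
$$\operatorname{ct}(u_rgw)=\operatorname{ct}(g_{\tau^\circ+r}w)\le R^{C_2}\qquad(r\in A_N),$$
where $C_2$ does not depend on $N$.

The components of $u_rgw$ at the other places do not depend on $r$ and are not negligible. By (2.2) and the lower bound on $|A_N|$, there is therefore $C_3$, independent of $N$, with
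$$\sup_{|r|\le R^N}\|u_rgw\|_k\le R^{C_3}.$$
The linear coefficient of this polynomial satisfies $\|egw\|_k\ll R^{C_3-N}$ for every $N$, so it is negligible. By (R2), the projection of $w$ to $W$ vanishes. Thus $w$ is $\mathbf G$-fixed, and $\operatorname{Lie}\mathbf M$ is an ideal.

**We have $\mathbf M=\mathbf G$.** The ideal is represented by a sequence of rational ideals, of which there are finitely many. If it is proper, then $\mathbf M$ has finite image in some $\mathbb Q$-simple factor of $\mathbf G$. The images of all the $\gamma_r$ in that factor then have norm at most $R^{C_4}$, with $C_4$ independent of $N$.

But $u$ is nontrivial in that factor, and $A_N$ contains elements with $|r|\gg R^{N-C_1}$. For large $N$ this contradicts (7.1) and (R1).

Hence $\mathbf G$ fixes $\xi^\circ$. So $\operatorname{Lie}L$ is an ideal of $\mathfrak g\otimes K$. It contains $\mathfrak h$, and is therefore all of $\mathfrak g\otimes K$. ∎

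**Proof of the upper bound in Theorem 1.** Apply Lemma 10 to the ball of radius $R^{-m}$. With Propositions 7 and 13 and (5.1), this gives
$$dm-C\le h([y]_m)=F(m)\le(d-c_0)m\qquad\text{for every }m.$$
This is false for large $m$. So the counterexample of §4.1 does not exist. ∎

## 8. The lower bound and the corollaries

**The lower bound.** Put $Q=2+\mathfrak D(g\Gamma,B)$. After multiplying by an $S$-unit, some nonzero $v\in V(\mathbb Z_S)$ satisfies $\|u_\tau gv\|\ll Q$ and $\|eu_\tau gv\|_k\ll Q/|B|$ on $B$. It suffices to find a ball of radius $\gg Q^{-O(1)}$, centred in a fixed compact set, that the segment misses. A bump function on that ball then gives the bound.

Fix a compact neighbourhood $\Omega$ of $1$ in $G$ and a large $A_0$. If $|B|\le Q^{A_0}$, the $\varepsilon$-neighbourhood of the segment has measure $O(Q^{A_0}\varepsilon^2)$, so such a ball exists.

Suppose $|B|>Q^{A_0}$. If $g'\in\Omega$ and $g'\Gamma$ is within $Q^{-A_0}$ of the segment, then some nonzero $w\in V(\mathbb Z_S)$ has
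$$\|w\|\ll Q,\qquad\|eg'w\|_k\ll Q^{1-A_0}.$$
There are $Q^{O(1)}$ candidates for $w$.

The function $g'\mapsto eg'w$ vanishes identically only if $w$ is $\mathbf G_1$-fixed. The space of $\mathbf G_1$-fixed vectors is defined over a number field. It contains no nonzero rational vector, because the Galois conjugates of $\mathbf G_1$ generate $\mathbf G$. Liouville's inequality therefore gives $\sup_{g'\in\Omega}\|eg'w\|_k\gg Q^{-O(1)}$.

These functions lie in a fixed finite-dimensional space of regular functions, so they satisfy the analogue of (2.2) on $\Omega$. Hence the points $g'$ in question have total measure $\ll Q^{O(1)-\alpha A_0}$. For large $A_0$ they do not cover $\Omega$. ∎

**Proof of Corollary 2.** Suppose $egv=0$ for some nonzero $v\in V(\mathbb Z_S)$. Then the orbit lies in the closed null set $\{g'\Gamma:gv\in g'\Gamma v\}$, contrary to density. Liouville's inequality therefore gives $\|egv\|_k\gg\|v\|^{-C}$ for every nonzero $v\in V(\mathbb Z_S)$. So (1.1) at $\tau=0$ forces $T\ll Q^{A(C+1)}$. Take $Q$ to be a small power of $T$. ∎

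**Proof of Corollary 3.** Since $a(\lambda)u_r=u_{\lambda^2r}a(\lambda)$, we may apply Theorem 1 to $a(\lambda)g\Gamma$ and $B=\{|\tau|\le|\lambda|^2\}$. If the first alternative fails, some nonzero $v\in V(\mathbb Z_S)$ satisfies
$$\sup_{|r|\le1}\|a(\lambda)u_rgv\|\le Q^A.$$
For $w$ in a nontrivial irreducible $H$-module, the highest weight coordinate of $u_rw$ has supremum $\gg\|w\|$ on $|r|\le1$. The element $a(\lambda)$ expands this coordinate by at least $|\lambda|$. Decomposing $gv$ into irreducible components and enlarging $A$ gives the second alternative. ∎

## References

[BH] T. Bénard, W. He, *Multislicing and effective equidistribution for random walks on some homogeneous spaces*, preprint, 2024.

[Bo] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.

[Cl] L. Clozel, *Démonstration de la conjecture τ*, Invent. Math. 151 (2003).

[DM] S. G. Dani, G. Margulis, *Limit distributions of orbits of unipotent flows and values of quadratic forms*, Adv. Soviet Math. 16 (1993).

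[E] M. Einsiedler, *Ratner's theorem on SL(2,ℝ)-invariant measures*, Jahresber. DMV 108 (2006).

[EMMV] M. Einsiedler, G. Margulis, A. Mohammadi, A. Venkatesh, *Effective equidistribution and property (τ)*, J. Amer. Math. Soc. 33 (2020).

[EMV] M. Einsiedler, G. Margulis, A. Venkatesh, *Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces*, Invent. Math. 177 (2009).

[GT] B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012).

[Hr] E. Hrushovski, *Stable group theory and approximate subgroups*, J. Amer. Math. Soc. 25 (2012).

[KM] D. Kleinbock, G. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998).

[KS] D. Kelmer, P. Sarnak, *Strong spectral gaps for compact quotients of products of PSL(2,ℝ)*, J. Eur. Math. Soc. 11 (2009).

[KT] D. Kleinbock, G. Tomanov, *Flows on S-arithmetic homogeneous spaces and applications to metric Diophantine approximation*, Comment. Math. Helv. 82 (2007).

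[L1] Z. Lin, *Polynomial effective density in quotient of SL₂(ℚₚ)×SL₂(ℚₚ)*, arXiv:2404.13931.

[L2] Z. Lin, *Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups*, arXiv:2511.15696.

[LM] E. Lindenstrauss, A. Mohammadi, *Polynomial effective density in quotients of ℍ³ and ℍ²×ℍ²*, Invent. Math. 231 (2023).

[LMMS] E. Lindenstrauss, G. Margulis, A. Mohammadi, N. Shah, *Quantitative behavior of unipotent flows and an effective avoidance principle*, arXiv:1904.00290.

[LMMSW] E. Lindenstrauss, G. Margulis, A. Mohammadi, N. Shah, A. Wieser, *An effective closing lemma for unipotent flows*, arXiv:2410.19305.

[LMW] E. Lindenstrauss, A. Mohammadi, Z. Wang, *Effective equidistribution for some one parameter unipotent flows*, arXiv:2211.11099.

[LMWY] E. Lindenstrauss, A. Mohammadi, Z. Wang, L. Yang, *Effective equidistribution in rank 2 homogeneous spaces and values of quadratic forms*, arXiv:2503.21064.

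[LMY] E. Lindenstrauss, A. Mohammadi, L. Yang, *Polynomially effective equidistribution for unipotent orbits in products of SL₂ factors*, arXiv:2601.09983.

[MT] G. Margulis, G. Tomanov, *Invariant measures for actions of unipotent groups over local fields on homogeneous spaces*, Invent. Math. 116 (1994).

[Ra] M. Ratner, *Raghunathan's topological conjecture and distributions of unipotent flows*, Duke Math. J. 63 (1991).

[Ve] A. Venkatesh, *Sparse equidistribution problems, period bounds and subconvexity*, Ann. of Math. 172 (2010).

[Y] L. Yang, *Effective version of Ratner's equidistribution theorem for SL(3,ℝ)*, Ann. of Math. (2025).
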